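\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Singular Sets of Limits of Minimal Disks]
{A Characterization of the Singular Sets of Limits of Embedded Minimal Disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which compact subsets of Euclidean 3-space occur as the set where the curvatures of a sequence of minimal disks, properly embedded in some open set, blow up. They are the sets that contain no simple closed curve and satisfy Whitney's condition for lying on a $C^{1,1}$ curve, relaxed at distance $\delta$ by a factor of $\log\log(1/\delta)$. In particular, every closed subset of a $C^{1,1}$ arc occurs, every blow-up set lies locally on a curve of class $C^{1,\alpha}$ for all $\alpha<1$, and some blow-up sets lie on no $C^{1,1}$ curve. This answers questions of White, and extends the constructions of Khan, Hoffman and White, and Kleene, where the singular set lies on a line.
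\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_n$ be minimal disks that are properly embedded in an open set $U\subset\RR^3$. A relatively closed set $K\subset U$ is the \emph{blow-up set} of the sequence if each point of $K$ is a limit of points $p_n\in\Sigma_n$ with $|A_{\Sigma_n}|(p_n)\to\infty$, while the curvatures are uniformly bounded on compact subsets of $U\setminus K$. Every sequence has a subsequence that has a blow-up set $K$ and converges to a minimal lamination of $U\setminus K$. We ask which sets $K$ arise.

When $U=\RR^3$, a nonempty blow-up set is a straight line, by work of Colding and Minicozzi \cite{CM4} and Meeks \cite{M}. For bounded $U$ there are many more examples. Colding and Minicozzi \cite{CM1} obtained a single point and Dean \cite{D} a finite subset of a line. Khan \cite{Kh} obtained a radius of the unit ball, and showed that the singularities of his limit lamination are removable except at the center. Hoffman and White \cite{HW1}, and Kleene \cite{Kl} by another method, obtained every closed subset of a line. Meeks and Weber \cite{MW} obtained every $C^{1,1}$ curve as the singular set of a limit of embedded minimal surfaces in a neighborhood of the curve.

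In the other direction, Meeks \cite{M} proved that a blow-up set which is a curve has class $C^{1,1}$, and White \cite{W} proved that every blow-up set lies locally on a $C^1$ curve. White asked whether $C^1$ can be replaced by $C^{1,1}$, and whether all closed subsets of $C^{1,1}$ (or of $C^1$) curves arise; see also questions Q2 and Q3 of \cite{HW1}.

In this paper we give a necessary and sufficient condition. Set
\[
\ell(t)=\log\log(100+1/t).
\]
We call a compact set $K\subset\RR^3$ \emph{admissible} if there are unit vectors $\nu(p)$, $p\in K$, and a constant $C$ such that, for all distinct $p,q\in K$,
\begin{equation}\label{e:adm}
\begin{split}
|\nu(p)\times\nu(q)|&\le C\,|p-q|,\\
|\nu(p)\times(q-p)|&\le C\,|p-q|^2\,\ell(|p-q|).
\end{split}
\end{equation}
Without the factor $\ell$, this is Whitney's condition for $K$ to lie locally on a $C^{1,1}$ curve tangent to $\nu$.

Our main result is Theorem \ref{t:main}. Theorem \ref{t:exist} supplies the examples.

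\begin{Thm}\label{t:exist}
Let $K$ be a nonempty admissible set that contains no simple closed curve. There are an embedded $C^1$ arc $\gamma$ with $K$ in its interior, an open set $U\supset K$ diffeomorphic to a ball, and minimal disks $\Sigma_n$ properly embedded in $U$, with the following properties:
\begin{enumerate}
\item[(a)] The curvatures of the $\Sigma_n$ blow up at every point of $K$.
\item[(b)] The curvatures are uniformly bounded on compact subsets of $U\setminus K$, and the $\Sigma_n$ converge to a minimal lamination of $U\setminus K$.
\item[(c)] The singularity of this lamination at $p\in K$ is removable if and only if $p$ is an interior point of $K$ relative to $\gamma$.
\item[(d)] If $B$ is a sufficiently small ball centered at a point of $K$, then $K\cap B$ is the blow-up set of a sequence of minimal disks properly embedded in $B$.
\end{enumerate}
\end{Thm}

Applying (d) at an endpoint of a segment and rescaling gives the singular set of \cite{Kh}. The next theorem says that the hypotheses of Theorem \ref{t:exist} cannot be weakened.

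\begin{Thm}\label{t:main}
Every compact subset of a blow-up set is admissible and contains no simple closed curve. Consequently, a compact set is a blow-up set in some open subset of $\RR^3$ if and only if it is admissible and contains no simple closed curve.
\end{Thm}

Together with Theorem \ref{t:exist}(d), this also determines the local structure of noncompact blow-up sets. As in \cite{MW}, the open set depends on $K$; we do not treat the global problem in a prescribed $U$. White's questions are answered as follows.

\begin{Cor}\label{c:white}
\begin{enumerate}
\item[(i)] Every closed subset of a compact embedded $C^{1,1}$ arc is a blow-up set.
\item[(ii)] Locally and after a rotation, every blow-up set lies on the graph of a function $\phi:\RR\to\RR^2$ with $|\phi'(t)-\phi'(t')|\le C|t-t'|\,\ell(|t-t'|)$.
\item[(iii)] The set $\{0\}\cup\{(t^2\ell(t),0,t): t=2^{-j},\ j\ge1\}$ is a blow-up set. It lies on no embedded $C^1$ curve whose unit tangent has modulus of continuity $o(t\,\ell(t))$, and so on no $C^{1,1}$ curve.
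\end{enumerate}
\end{Cor}

The iterated logarithm has a simple origin. Between consecutive singular points at distance $\delta$, the limit lamination contains an infinite-valued graph that is conformally a strip of width about $\log(1/\delta)$. The conjugate of a harmonic function of size $\delta$ on such a strip can vary by $\delta\log\log(1/\delta)$ at unit distance from the edges, and by no more.

Our construction uses the Bj\"orling formula with a spinning normal, as in \cite{MW}, and superposes poles outside a thin domain, as in \cite{CM1,D,Kh,Kl}. Embeddedness comes from a foliation that replaces the rotated disks of \cite{HW1}. The main new step is a perturbation that moves the axis sideways by $\delta^2\ell(\delta)$ across a gap of length $\delta$ without making the sheets cross. The proof of necessity starts from the structure theory of \cite{CM3,CM4,M,MR,W}. The new step there is a sharp estimate of the Weierstrass integrals along the axis.

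\section{Notation}

We write points of $\RR^3$ as $(\zeta,x_3)$ with $\zeta=x_1+ix_2$, and use $s=\theta+i\tau$ on parameter domains in $\CC$. The dot product is extended to $\CC^3$ bilinearly. The unit normal of a surface is $\nn$ and its second fundamental form is $A$. A multi-valued graph is a graph over a region in the universal cover of a punctured plane.

We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. The constants may depend on the set or the sequence under study, but not on $n$ or on the pair of points considered. The function $\ell$ is decreasing, $\ell\ge1$, and $t\,\ell(t)$ is increasing. We use without comment that a minimal disk properly embedded in $U$ meets each ball in $U$ in a union of disks, by the convex hull property.

\section{The Weierstrass representation}

We use the representation in Bj\"orling's form. Fix a compact set $\cV\subset\RR^3$ that misses some closed ray from the origin. Off this ray, stereographic projection gives a real-analytic, positively oriented orthonormal frame $N_1(v)$, $N_2(v)$, $T(v)=v/|v|$. The frame and $\|v\|=(v\cdot v)^{1/2}$ extend holomorphically past a small compact neighborhood $\cN$ of $\cV$ in $\CC^3$. Put $E=N_1+iN_2$ and $E^\sharp=N_1-iN_2$.

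Let $\Omega^*=\{|\tau|\le\tau^*(\theta)\}$, where $\tau^*$ is positive and continuous. Our data are a function $f$ and a $\CC^3$-valued function $v$, holomorphic near $\Omega^*$ and real on $\RR$, with $v(\RR)\subset\cV$. We assume that $|f|\sinh|\tau|\ge1$ on $\partial\Omega^*$ and that, on $\Omega^*$,
\begin{gather}
0<\re f,\qquad |f|\lesssim1,\qquad |f'|\le\tfrac1{10}\re f,\label{e:H1}\\
|f|+|v'|\lesssim|f|^{-1/8}\re f,\label{e:H2}\\
|v'\cdot E(v)|\lesssim\big(1+(|f|e^{\tau})^{-1/4}\big)\re f\quad\text{wherever }v\in\cN.\label{e:H3}
\end{gather}
For small $r_0>0$ let $\Omega=\{s\in\Omega^*:|f|\sinh|\tau|\le r_0\}$. By \eqref{e:H1}, $|f|\sinh|\tau|$ increases with $|\tau|$, so $\Omega$ has the same form as $\Omega^*$. Let $c$ be a primitive of $fv$ that is real on $\RR$. For $t\in\RR$ put $\lambda=e^{i(s+t)}$ and
\begin{equation}\label{e:W}
X_t(s)=c(0)+\re\int_0^s f\,\|v\|\Big(T-\frac i2\big(\lambda^{-1}E+\lambda E^\sharp\big)\Big)\,ds ,
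\end{equation}
where the frame is evaluated at $v$. Provided $v(\Omega)\subset\cN$, the integrand is a nonzero null vector. Then $X_t$ is a conformal minimal immersion of $\Omega$ with $X_t=c$ on $\RR$.

Integrating vertically and using $\overline{E^\sharp(v(s))}=E(v(\bar s))$, we find that $X_t(\theta+i\tau)=\Psi(\theta,\tau e^{i(\theta+t)})$, where
\begin{gather*}
\Psi(\theta,\tau e^{i\varphi})=\re c(\theta+i\tau)+\re\big(e^{-i\varphi}V(\theta,\tau)\big),\\
V(\theta,\tau)=\frac12\int_{-\tau}^{\tau}e^\sigma\,(f\|v\|E)(\theta+i\sigma)\,d\sigma .
\end{gather*}
Since $\re c$ is even in $\tau$ and $V$ is odd, $\Psi$ is well defined and smooth on the solid region $\cD=\{(\theta,\tau e^{i\varphi}):\theta+i\tau\in\Omega\}\subset\RR\times\CC$. Thus $X_0(\Omega)$ is the image under $\Psi$ of a piece of the standard helicoid.

\begin{Lem}\label{l:Psi}
If $r_0$ is small, depending only on $\cV$, $\cN$ and the constants in \eqref{e:H1}--\eqref{e:H3}, then $v(\Omega)\subset\cN$ and the following hold, with constants independent of $r_0$.
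\begin{enumerate}
\item[(a)] $\Psi$ is a local diffeomorphism.
\item[(b)] The vector $\Psi-c(\theta)$ and its component normal to $v(\theta)$ both have length $\approx|f|\sinh|\tau|$.
\item[(c)] The curvature of $X_0$ satisfies $|A|\lesssim(|f|e^{|\tau|})^{-1}$. At real points where $f$ is sufficiently small, $|A|\approx1/f$.
\end{enumerate}
\end{Lem}

\begin{proof}
Fix $\theta+i\tau\in\Omega$. Since $X_t(\bar s)=X_{t+\pi}(s)$, we may assume $\tau\ge0$. A subscript $\sigma\in[-\tau,\tau]$ denotes the value at $\theta+i\sigma$, and $f=f_\tau$. Put $R=|f|e^\tau$ and $m=\min(\tau,1)$, so that $R\lesssim1$ and $Rm\lesssim r_0$. By \eqref{e:H1}, $\log|f_\sigma|$ and $\log\re f_\sigma$ are even, $\frac1{10}$-Lipschitz functions of $\sigma$. Hence by \eqref{e:H2} the quantity $\epsilon=\int_{-\tau}^\tau|v'_\sigma|\,d\sigma$ satisfies
\begin{equation}\label{e:osc}
\epsilon\le\frac{\epsilon\,|f|}{\re f}\lesssim\tau e^{\tau/10}|f|^{3/4}\lesssim r_0^{3/4}.
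\end{equation}
So $v(\Omega)\subset\cN$, and along the vertical segment the frame is within $O(\epsilon)$ of the real frame at $\theta$.

(a) At $\tau=0$ the differential of $\Psi$ is $f|v|$ times an isometry. For $\tau>0$, the vectors $\partial_\tau\Psi$ and $(\partial_\theta+\partial_\varphi)\Psi$ span the tangent plane of $X_{\varphi-\theta}$. We must therefore show that $\nn\cdot\partial_\varphi\Psi=\im(e^{-i\varphi}\nn\cdot V)$ is not zero.

The normal is determined by the null vector $\lambda T-\frac i2(E+\lambda^2E^\sharp)$, where $\lambda=e^{i\varphi-\tau}$. It is a smooth function of the frame and of $\lambda$ in the closed unit disk. So is $\nn\cdot E/\lambda=-2i\,\nn\cdot T-\lambda\,\nn\cdot E^\sharp$. For a real frame, and the appropriate orientation, this equals $-2i/(1+|\lambda|^2)$. Therefore
\begin{equation}\label{e:nE}
e^{-i\varphi}\,\nn\cdot E_\tau=-i\,(1+O(\epsilon))/\cosh\tau .
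\end{equation}
For $\sigma\le\sigma'\le\tau$, expand the null vector $E_\sigma$ as
\[
E_\sigma=\alpha E_{\sigma'}+\beta T_{\sigma'}-\frac{\beta^2}{4\alpha}E^\sharp_{\sigma'},\qquad\alpha=1+O(\epsilon),\quad\beta=E_\sigma\cdot T_{\sigma'}=O(\epsilon).
\]
Then $|\partial_{\sigma'}\beta|\lesssim|v'\cdot E|_{\sigma'}+|\beta||v'_{\sigma'}|$. By Gronwall's inequality and \eqref{e:H3}, at $\sigma'=\tau$ we have
\[
|\beta|\lesssim\int_\sigma^\tau|v'\cdot E|\lesssim R^{-1/4}(\re f)\,(\tau-\sigma)\,e^{0.4(\tau-\sigma)} .
\]
As $e^\sigma|f_\sigma|\le R\,e^{-0.9(\tau-\sigma)}$, it follows that
\[
\int_{-\tau}^\tau e^\sigma|f_\sigma||\beta|\,d\sigma\lesssim R^{3/4}m^2\re f\lesssim r_0^{3/4}m\re f .
\]
Now $\nn\cdot E_\sigma=\alpha\,\nn\cdot E_\tau+O(|\beta|)$. Using \eqref{e:nE}, we get
\[
-\nn\cdot\partial_\varphi\Psi=\frac{|v(\theta)|}{2\cosh\tau}\int_{-\tau}^\tau e^\sigma\re f_\sigma\,d\sigma+O(\epsilon\,m|f|)+O(r_0^{3/4}m\re f).
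\]
The first term is $\approx m\re f$. By \eqref{e:osc} it dominates the others when $r_0$ is small.

(b) Up to errors $O(\epsilon|f|\sinh\tau)$, we have
\[
\re c(\theta+i\tau)-c(\theta)=-v(\theta)\int_0^\tau\im f_\sigma\,d\sigma,\qquad
V=\tfrac12|v(\theta)|\,E_0\int_{-\tau}^\tau e^\sigma f_\sigma\,d\sigma .
\]
The first vector is $O(|f|\sinh\tau)$ and is parallel to $v(\theta)$. Also $|f_\sigma/f-1|\le e^{(\tau-\sigma)/10}-1$, and the average of the right side with weight $e^\sigma$ is at most $1/9$. So the last integral has modulus $\approx|f|\sinh\tau$, which gives (b).

(c) The conformal factor of $X_t$ is $\approx R$, and $|d\nn|\lesssim|v'|+|\lambda|\lesssim1$. On the real axis the normal of $X_0$ is $\pm(\sin\theta\,N_1-\cos\theta\,N_2)$, so $|\partial_\theta\nn|=1+O(f^{7/8})$ by \eqref{e:H2}.
\end{proof}

\section{Proof of the Main Theorems}

Sections \ref{s:links} and \ref{s:exist} prove Theorem \ref{t:exist}. Sections \ref{s:structure}--\ref{s:main} prove Theorem \ref{t:main} and Corollary \ref{c:white}.

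\subsection{Weierstrass data joining two points}\label{s:links}

Let $K$ be as in Theorem \ref{t:exist}.

\begin{Lem}\label{l:arc}
$K$ lies in the interior of a compact embedded $C^1$ arc $\gamma_0$ whose unit tangent on $K$ is $\pm\nu$.
\end{Lem}

\begin{proof}
By \eqref{e:adm}, near each of its points $K$ is a graph over a closed subset of a line. Whenever $p,q$ are consecutive on such a graph and $|p-q|<r$, join them by the cubic arc with end velocities $|p-q|\nu(p)$ and $|p-q|\nu(q)$, with signs chosen to point from $p$ to $q$. By \eqref{e:adm}, for small $r$ the resulting set $K_r$ is a compact $C^1$ one-manifold with boundary, tangent to $\nu$, together with finitely many points.

The sets $K_r$ decrease to $K$ as $r\to0$, and a simple closed curve in one of them is a component of all the larger ones. There are finitely many components and $K$ contains no simple closed curve. So for small $r$ the set $K_r$ consists of finitely many disjoint arcs and points. Join these in $\RR^3$ into one arc and prolong it at both ends.
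\end{proof}

Parametrize $\gamma_0$ by arc length. Let $K'$ be $K$ together with the two endpoints, ordered along $\gamma_0$, and let $\nu$ now denote the unit tangent. Then \eqref{e:adm} holds on $K'$, and $\nu$ is Lipschitz there. A \emph{gap} is a pair of consecutive points of $K'$.

Fix a small $\delta_0>0$. A pair $p<q$ in $K'$ is \emph{short} if $|p-q|\le\delta_0$; we then put $\delta=|p-q|$ and $L=\log(1/\delta)$. The finitely many gaps that are not short are \emph{long}; for these, $\delta$ is the arc length from $p$ to $q$ and $L=\log(1/\delta_0)$. In both cases $L$ is large and $\delta e^L\ge1$. Let $E_p=N_1+iN_2$ for some positively oriented orthonormal basis $N_1,N_2,\nu(p)$.

\begin{Lem}\label{l:link}
For each short or long pair there are $f$ and $v$, real on $\RR$ and holomorphic near
\[
\Omega^*=\{|\tau|\le L+2\log(L+|\theta|)\},
\]
with the following properties on $\Omega^*$.
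\begin{enumerate}
\item[(a)] $(f,v,v')$ tends uniformly to $(0,\nu(p),0)$ as $\theta\to-\infty$ and to $(0,\nu(q),0)$ as $\theta\to\infty$. Also $\int_\RR f=\delta$ and $\int_\RR fv=q-p$.
\item[(b)] $\re f>0$, $|f|\lesssim\delta$ and $|f'|\le\frac1{10}\re f$. On $\partial\Omega^*$, $\re f\,\sinh|\tau|\ge1$.
\item[(c)] $|f|+|v'|\lesssim\re f$ if $|\theta|\ge10L$ or if the pair is long.
\item[(d)] If the pair is short then, with constants independent of $\delta_0$,
\begin{gather*}
|v-\nu(p)|\lesssim\delta^{19/20},\qquad|f|+|v'|\lesssim\delta^{-1/20}\re f,\\
|v'\cdot E_p|+|v'|\,|v-\nu(p)|\lesssim\big(1+(\delta e^\tau)^{-1/4}\big)\re f .
\end{gather*}
\end{enumerate}
\end{Lem}

\begin{proof}
Put $d=L^{3/4}$, $\Lambda=L+d$, $W=L/(L^2+\theta^2)$, and
\[
\psi(s)=\frac12+\frac1\pi\arctan\frac s\Lambda,\qquad F=\psi'=\frac{\Lambda}{\pi(s^2+\Lambda^2)},\qquad f=\delta F .
\]
We estimate
\[
\re F=\frac\Lambda\pi\,\frac{\theta^2+\Lambda^2-\tau^2}{|s-i\Lambda|^2\,|s+i\Lambda|^2}
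\]
on the larger domain $|\tau|\le L+3\log(L+|\theta|)$, taking $\tau\ge0$ by symmetry. If $|\theta|\ge10L$, then $\tau\le|\theta|/5$ and $\re F\approx|F|\approx W$. If $|\theta|\le10L$, then $\Lambda-\tau\ge d/2$ and $|s+i\Lambda|\approx L$, and $\theta^2+\Lambda^2-\tau^2$ is at least $\max(|s-i\Lambda|^2,\Lambda d/2)$. Hence, for both signs of $\tau$,
\begin{equation}\label{e:F}
W\lesssim\re F\le|F|\lesssim L^{1/4}W,\qquad\re F\gtrsim\frac d{|s-i\Lambda|^2}\ \text{ if }|\theta|\le10L .
\end{equation}
The larger domain contains the disk of radius $20$ about each point of $\Omega^*$. The gradient estimate for positive harmonic functions then gives $|F'|\le\frac1{10}\re F$ on $\Omega^*$. On $\partial\Omega^*$ we have $\re f\,\sinh|\tau|\gtrsim\delta e^LL\ge L$. This proves (b).

Let $\xi(s)=\psi(s/2)$. On $\Omega^*$ we have $|\xi'|\lesssim W$, so $\xi$ is bounded and tends to $0$ and $1$ at the two ends.

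For a long pair with $p=\gamma_0(t)$, the vector $\gamma_0'(t+\delta\psi(\theta))$ is a continuous function of $\xi(\theta)\in[0,1]$. It has the end values and the integral required in (a). Approximate it uniformly by a polynomial in $\xi$ satisfying the same three linear conditions, and let $v$ be this polynomial. Then (a) and (c) hold, since there are finitely many long pairs.

For a short pair, define the entire functions
\[
\chi(s)=\frac1{d\sqrt\pi}\int_{-\infty}^se^{-(z-iL)^2/d^2}\,dz,\qquad\chi^*(s)=\overline{\chi(\bar s)},
\]
which also tend to $0$ and $1$ at the ends of $\Omega^*$. Let $I=\int_\RR(\chi-\xi)F$. Integrating by parts and moving the contour to $\tau=L$, where $\chi'$ is a positive Gaussian of mass one, we get
\[
-\im I=\frac1{2\pi}\int_{\tau=L}\chi'(s)\,\log\frac{|s+i\Lambda|}{|s-i\Lambda|}\,d\theta .
\]
The logarithm is positive, and it is at least $\log(L/d)$ for $|\theta|\le d$. Therefore
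\begin{equation}\label{e:gain}
|I|\gtrsim\log L\approx\ell(\delta).
\end{equation}
For $\mu\in\CC$ and $y\in\RR^3$ set
\[
v=\nu(p)+(\nu(q)-\nu(p))\,\xi+y\,\xi(1-\xi)+\mu(\chi-\xi)\overline{E_p}+\bar\mu(\chi^*-\xi)E_p .
\]
Choose $\mu$ so that $2\re(\mu I\overline{E_p})$ is the component of $(q-p)/\delta$ normal to $\nu(p)$. By \eqref{e:adm} and \eqref{e:gain}, $|\mu|\lesssim\delta$. The component of $(q-p)/\delta$ along $\nu(p)$ is $1+O(\delta^2\ell(\delta)^2)$. Also $|\nu(q)-\nu(p)|\lesssim\delta$, and $\int_\RR\xi(1-\xi)F$ is a positive absolute constant. So some $y=O(\delta)$ gives $\int_\RR fv=q-p$.

It remains to estimate $|\chi'|=(d\sqrt\pi)^{-1}\exp\big(((L-\tau)^2-\theta^2)/d^2\big)$. If $|\theta|\ge10L$, then $|\chi'|+|(\chi^*)'|\lesssim d^{-1}e^{-\theta^2/(2d^2)}\lesssim W$, which completes (a) and (c). If $|\theta|\le10L$, then $|\chi'|+|(\chi^*)'|\lesssim e^{9\sqrt L}\lesssim\delta^{-1/20}W$. Thus $|v'|\lesssim\delta^{19/20}W$ everywhere. This gives the first line of (d), and also $|v'||v-\nu(p)|\lesssim\re f$.

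Finally, $E_p\cdot E_p=0$, so $|v'\cdot E_p|\lesssim\delta W+\delta|\chi'|$. For $|\theta|\le10L$ we have $-d\le L-\tau\le3L$, and \eqref{e:F} gives
\[
\frac{|\chi'|}{\re F}\lesssim\frac{d^2+\theta^2+(L-\tau)^2}{d^2}\,e^{((L-\tau)^2-\theta^2)/d^2}\lesssim e^{2(L-\tau)^2/d^2}\lesssim1+e^{(L-\tau)/4}.
\]
Since $e^{-L}=\delta$, this proves (d).
\end{proof}

We call the curve $\theta\mapsto p+\int_{-\infty}^\theta fv$ the \emph{link} from $p$ to $q$. Let $\gamma$ be obtained from $\gamma_0$ by replacing the arc across each gap by its link. If the gap has parameter interval $(t,t')$, parametrize the link by $t+(t'-t)\psi(\theta)$. Its velocity is then $\delta v/(t'-t)$. By taking $\delta_0$ small and then the polynomial approximations close, we make the Lipschitz constant of $\gamma-\gamma_0$ as small as we wish. So $\gamma$ is embedded. Its direction is continuous by (a) and (d), so it is a $C^1$ arc.

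The set $\nu(K')$ is compact and has finite length. For small $\delta_0$, the directions of $v(\RR)$ for all short pairs therefore miss a fixed spherical cap. The long pairs contribute finitely many polynomial arcs. Hence we can fix a compact set $\cV$ that misses a closed ray from the origin and contains a uniform neighborhood of all the sets $v(\RR)$.

\subsection{Proof of Theorem \ref{t:exist}}\label{s:exist}

Choose increasing finite sets $K_n\subset K'$ that contain the endpoints of $\gamma$ and eventually contain each gap. We require that consecutive points of $K_n$ either form a gap or lie within distance $\min(\delta_0,1/n)$ along $\gamma_0$. Write $K_n=\{p_0<\dots<p_J\}$, and let $f_j,v_j,L_j,\Omega_j^*$ belong to the pair $p_{j-1},p_j$. For a large number $S=S_n$, define on $\Omega^*=\bigcap_j(\Omega_j^*+jS)$
\[
f(s)=\sum_{j=1}^Jf_j(s-jS),\qquad v(s)=\nu(p_0)+\sum_{j=1}^J\big(v_j(s-jS)-\nu(p_{j-1})\big),
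\]
and put $c(s)=p_0+\int_{-\infty}^sfv$.

Lemma \ref{l:link}(b) gives \eqref{e:H1} and the condition on $\partial\Omega^*$. Outside the compact pieces $|\theta-jS|\le10L_j$, summing Lemma \ref{l:link}(c) gives $|f|+|v'|\lesssim\re f$, which implies \eqref{e:H2} and \eqref{e:H3}. On the $j$th piece, translated back to the origin, $(f,v,v')$ tends uniformly to $(f_j,v_j,v_j')$ as $S\to\infty$, and $\re f_j$ has a positive lower bound. There \eqref{e:H2} and \eqref{e:H3} follow for large $S$ from Lemma \ref{l:link}(b)--(d), because $E(v)$ is within $O(|v-\nu(p)|)$ of a unit multiple of $E_p$. For large $S$ we also have $v(\RR)\subset\cV$. So Lemma \ref{l:Psi} applies with $r_0$ independent of $n$.

By Lemma \ref{l:link}(a) and (d), increasing $S_n$ ensures three further properties:
\begin{enumerate}
\item The curves $c(\RR)$ converge to $\gamma$ in $C^1$ as $n\to\infty$.
\item For each gap, after translation in $\theta$, the functions $f$ and $c$ converge locally uniformly on $\RR$ to those of its link.
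\item At $\theta=(j+\frac12)S$ we have $f\le1/n$ and $|c-p_j|\le1/n$.
\end{enumerate}

\subsubsection{The embedded disks}
Prolong $\gamma$ slightly and mollify it at scale $r_0$, obtaining a smooth arc $\tilde\gamma$. As $r_0\to0$, this arc converges in $C^1$, moves points by $o(r_0)$, and has curvature $o(1/r_0)$. Its normal injectivity radius divided by $r_0$ tends to infinity. By Lemma \ref{l:Psi}(b) and (1), there are constants $c_1,C_1>0$, independent of the small number $r_0$, such that for large $n$
\[
\dist(\Psi,\tilde\gamma)\le C_1r_0\ \text{ on }\cD,\qquad\dist(\Psi,\tilde\gamma)\ge2c_1r_0\ \text{ on }\partial\cD .
\]
Fix an open subarc of $\gamma$ that contains $K$ and whose closure omits the endpoints. Then fix $r_0$ small. Let $U$ be the union of the open normal disks of radius $c_1r_0$ along the corresponding subarc of $\tilde\gamma$.

For large $|\theta|$ the values of $\Psi$ are within $O(r_0)$ of the endpoints of $\gamma$, and so lie outside $U$. Thus $\Psi:\Psi^{-1}(U)\to U$ is a proper local diffeomorphism, and hence a covering. Since $U$ is simply connected, $\Psi$ maps each component of $\Psi^{-1}(U)$ diffeomorphically onto $U$.

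By (1), $U$ contains an arc of $c(\RR)$ that runs past all of $K$. Let $\Omega_n$ be the component of $X_0^{-1}(U)$ containing the parameters of this arc, and let $\Sigma_n=X_0(\Omega_n)$. The helicoid is properly embedded in $\cD$, so $\Sigma_n$ is properly embedded in $U$.

To see that $\Sigma_n$ is a disk, let $\Delta\subset\Omega$ be bounded by a Jordan curve in $\Omega_n$. In the tube of radius $C_1r_0$, the Hessian of $\frac12\dist(\cdot,\tilde\gamma)^2$ has eigenvalues $1,1,o(1)$, so this function is subharmonic on $X_0(\Delta)$. The parameter of the nearest point of $\tilde\gamma$ has planar level sets, so it has no interior extremum on a nonflat minimal surface. Hence $X_0(\Delta)\subset U$ and $\Delta\subset\Omega_n$.

\subsubsection{Proof of Theorem \ref{t:exist}(a) and (b)}
Each point of $K$ is within $1/n$ of $K_n$, so (a) follows from (3) and Lemma \ref{l:Psi}(c).

Suppose that $|A|\to\infty$ at points $X_0(\theta_n+i\tau_n)$ converging to $x\in U$, along a subsequence. By Lemma \ref{l:Psi}(c), $|f|e^{|\tau_n|}\to0$ at these points. Then $f(\theta_n)\to0$ by \eqref{e:H1}, and $c(\theta_n)\to x$ by Lemma \ref{l:Psi}(b). So $x\in\gamma$. By (1) and (2), $x$ is not interior to the link of a gap. Hence $x\in K$. Passing to a subsequence gives (b).

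\subsubsection{Proof of Theorem \ref{t:exist}(c) and (d)}
By (2) and Lemma \ref{l:Psi}(c), the curvature of the limit lamination along the link of a gap tends to infinity at each end that lies in $K$. A point of $K$ that is not interior relative to $\gamma$ is such an end or a limit of such ends. So the singularity there is not removable. If $p$ is interior, consider the smooth leaves $L_q$ given by (F1) below, for $q\in\gamma$ near $p$. They are disjoint graphs that vary continuously and are orthogonal to $\gamma$, so they foliate a neighborhood of $p$. This proves (c).

For (d), take $B$ so small that $\gamma\cap B$ is a single arc transverse to $\partial B$. For large $n$, keep the component of $\Sigma_n\cap B$ that contains the arc $c(\RR)\cap B$. \qed

\subsection{The structure near a blow-up point}\label{s:structure}

From now on, $K$ is the blow-up set of an arbitrary sequence $\Sigma_n$. We pass to a subsequence that converges off $K$ to a lamination $\cL$. We use the following known results.

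\begin{enumerate}
\item[(F1)] (\cite[Theorem 5.8]{CM3}, \cite[Theorem 4]{W}.) Each point of $K$ lies in a ball $B$ with these properties. Through each $p\in K\cap B$ there is a minimal graph $L_p$, properly embedded in $B$, such that $L_p\setminus\{p\}$ is a leaf of $\cL\cap B$. It depends continuously on $p$ in the smooth topology. The set $K\cap B$ lies on an embedded $C^1$ curve that is orthogonal to $L_p$ at each $p$.

\item[(F2)] (\cite{CM4,M,MR}; see \cite[Theorem 5]{W} and \cite[Section 1]{HW2}.) Consider minimal surfaces, properly embedded in balls that exhaust $\RR^3$, whose components are disks. Suppose that each has $|A|\ge1$ somewhere in the closed unit ball. Then a subsequence either converges smoothly with multiplicity one to a helicoid, or has a line as blow-up set and converges off that line to the foliation by the planes perpendicular to it.

\item[(F3)] (\cite[Theorem 0.2]{CM3}.) Given $\epsilon>0$ there are $C_1,C_2$ as follows. Let $0\in\Sigma\subset B_R$ be an embedded minimal disk with $\partial\Sigma\subset\partial B_R$ and $\max_{B_r\cap\Sigma}|A|\ge2C_1/r$ for some $r<R$. Then, after a rotation, $\Sigma$ contains a $2$-valued graph with gradient at most $\epsilon$ over $\{2r<|\zeta|<R/C_2\}$.
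\end{enumerate}

The helicoid case of (F2) is usually stated for connected surfaces. Further components cannot survive in that limit, because a helicoid is unstable and crosses every plane and every other helicoid.

Let $\nu(p)$ be the unit normal of $L_p$ at $p$. Fix a point of $K$, which we take to be $0$, and choose the signs of $\nu$ continuously near it. For distinct $p,q\in K$ near $0$, the surfaces $L_p$ and $L_q$ are disjoint graphs over a fixed disk. Their difference solves a uniformly elliptic linear equation, so the Harnack and Schauder estimates bound its $C^1$ norm on a smaller disk by $C|p-q|$. In particular, as in \cite{M},
\begin{equation}\label{e:lip}
|\nu(p)-\nu(q)|\lesssim|p-q| .
\end{equation}

The next two lemmas give the familiar double spiral staircase picture (compare \cite{BB,M}) in the form that we need.

\begin{Lem}\label{l:vertical}
Let $n_i\to\infty$, $x_i\to0$ and $s_i\to0$. If the surfaces $(\Sigma_{n_i}-x_i)/s_i$ have $|A|\ge1$ somewhere in the closed unit ball and converge as in (F2), then the axis of the helicoid, or the singular line, is parallel to $\nu(0)$.
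\end{Lem}

\begin{proof}
Fix $\epsilon>0$ and apply (F3) at a point within $s_i$ of $x_i$ where $|A|\ge1/s_i$. We obtain $2$-valued graphs with gradient at most $\epsilon$, inner radius $O(s_i)$ and fixed outer radius. We may assume that their base planes converge to a plane $\Pi$. The graphs persist out to infinity in the rescaled limit, so its axis makes an angle at most $\epsilon$ with the normal of $\Pi$.

Now let $t_i\to0$ slowly. Then $(|x_i|+s_i)/t_i\to0$, the curvatures of $\Sigma_{n_i}/t_i$ blow up at $0$, and a subsequential limit has the tangent plane of $L_0$ as a leaf. By (F2), this limit is the foliation by planes normal to $\nu(0)$. The same graphs persist in it, so $\nu(0)$ also makes an angle at most $\epsilon$ with the normal of $\Pi$. Let $\epsilon\to0$.
\end{proof}

Given a unit vector $e$, call $x\in\Sigma_n$ \emph{axial} if $e$ is tangent to $\Sigma_n$ at $x$, and put $\rho(x)=\sqrt2/|A|(x)$.

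\begin{Lem}\label{l:stair}
For every sufficiently small $\eta>0$ there is $\kappa>1$ such that, given $\epsilon>0$, the following holds for $r_1$ small and $n$ large. Let $|e-\nu(0)|\le r_1$, use coordinates in which $e$ is vertical, and let $x\in B_{r_1}$ be axial, with $\rho=\rho(x)$.
\begin{enumerate}
\item[(a)] In $B_{1/\epsilon}$, the surface $(\Sigma_n-x)/\rho$ is $\epsilon$-close in $C^3$ to a helicoid $\{(re^{i\varphi},\pm(\varphi-\varphi_0)):r,\varphi\in\RR\}$.
\item[(b)] Each half of this helicoidal piece continues in $\Sigma_n$ as a multi-valued graph $u(r,\varphi)$ with $|\nabla u|\le\eta$ over $\kappa\rho\le r\le10r_1$, $|\varphi|\le8\pi$. Here $(r,\varphi)$ are polar coordinates about $\zeta(x)$, and $\varphi=0$ corresponds to the half-ruling from $x$. For $|\varphi|\le6\pi$, the separation $w=u(r,\varphi+2\pi)-u(r,\varphi)$ is nonzero and
\begin{equation}\label{e:sub}
|\nabla w|\le|w|/(10\,r).
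\end{equation}
\end{enumerate}
\end{Lem}

\begin{proof}
If (a) fails, there are counterexamples $x_i\to0$ with $n_i\to\infty$ and $e_i\to\nu(0)$. Let $s_i$ be the least $s$ such that $|A|\ge1/s$ somewhere in $\overline{B_s(x_i)}\cap\Sigma_{n_i}$. Since $0\in K$, $s_i\to0$. Apply Lemma \ref{l:vertical}. The rescaled curvatures are bounded near the origin, where the limiting tangent plane contains $\nu(0)$. So the limit is a helicoid with the origin on its axis, a contradiction.

Next, if $y\in\Sigma_n$ is sufficiently near $0$ and has slope at least $\eta$, then
\begin{equation}\label{e:cone}
|\zeta(y)-\zeta(x)|\le2\rho/\eta+|y-x|/10 .
\end{equation}
Indeed, take a sequence of counterexamples. If $|y-x|/\rho$ stays bounded, we contradict (a), because the helicoid in (a) has slope $1/r$ at distance $r$ from its axis. Otherwise, rescale about $x$ by $1/|y-x|$. By Lemma \ref{l:vertical}, a subsequence converges to the horizontal foliation, with the vertical axis as singular line. The limit of $y$ must lie on that line, which is again a contradiction.

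There is an $N$ such that \eqref{e:sub} holds at $(r_*,\varphi_*)$ whenever $u$ is defined for $|\log(r/r_*)|\le N$ and $|\varphi-\varphi_*|\le N+2\pi$, has sufficiently small gradient, and has nonzero separation (compare \cite[Proposition II.2.12]{CM2}). Otherwise, by the Harnack and Schauder estimates, normalized separations would converge to a nonconstant positive harmonic function on the universal cover of $\CC\setminus\{0\}$, contrary to Liouville's theorem.

Take $\eta\le1/(N+100)$. Starting on the helicoidal piece at $r=10\rho/\eta$, lift the radial rays with $|\varphi|\le N+8\pi$ to $\Sigma_n$. While the slope is at most $\eta$ we have $|y-x|\le2r$, so \eqref{e:cone} prevents the slope from reaching $\eta$. For small $r_1$, the lifts therefore continue to $r=10e^Nr_1$. The separation cannot vanish, by embeddedness and uniqueness of lifts. This gives (b) with $\kappa=10e^N/\eta$.
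\end{proof}

We note two further facts. First, for fixed $e$, each $p\in K$ is a limit of axial points. Otherwise the Jacobi field $\nn\cdot e$ would have no zero near $p$ along a subsequence, and the curvature estimate for stable surfaces \cite{S} would apply. Second, if axial points $x_n$ as in the lemma converge to $x$, then (a) implies
\begin{equation}\label{e:rho}
\limsup\rho(x_n)\le\epsilon\dist(x,K).
\end{equation}

\subsection{The estimate across a gap}\label{s:gap}

\begin{Lem}\label{l:gap}
Let $p,q\in K$ be sufficiently close to $0$ and consecutive on the curve in (F1), and let $\delta=|p-q|$. Then $|\nu(p)\times(q-p)|\lesssim\delta^2\ell(\delta)$.
\end{Lem}

The proof occupies this subsection. Fix small $\eta$, then $\epsilon$ much smaller than $1/\kappa$, then small $r_1$, and dilate so that $r_1=1$. Take $e=\nu(p)$. Use coordinates in which $e$ is vertical, $p$ is the origin, and $q$ is above $p$. Write $\ell=\ell(\delta)$. We must show that $|\zeta(q)|\lesssim\delta^2\ell$. Over $|\zeta|\le20$, the leaves $L_p$ and $L_q$ are graphs of functions with
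\[
0<u_q-u_p\lesssim\delta,\qquad|\nabla u_p|\le\eta,\qquad|\nabla u_p|\lesssim|\zeta| .
\]

\subsubsection{The axis and its turns}
By Lemma \ref{l:stair}(a), the axial points of $\Sigma_n$ form smooth, nearly vertical curves with no endpoints in the ball where the lemma applies. Along a subsequence, one of these converges to a nearly vertical Lipschitz curve through $p$. At its points outside $K$, the tangent plane of $\cL$ is vertical. So it crosses $L_q$ at $q$. Let $\Gamma$ be its open arc from $p$ to $q$, which has length $O(\delta)$.

There is no point of $K$ strictly between $L_p$ and $L_q$, and leaves do not cross. So Lemma \ref{l:stair} passes to the limit at each point of $\Gamma$, and the resulting graphs lie between $L_p$ and $L_q$ in the leaf containing $\Gamma$. We work on the universal cover $M$ of that leaf, and choose one side of $\Gamma$.

The half-ruling on that side turns at rate $\approx1/\rho$ along $\Gamma$, counterclockwise after a reflection. By \eqref{e:rho}, it turns infinitely often at both ends. Let $x_k$, $k\in\mathbf Z$, be the successive points where it points along the positive real $\zeta$-axis. Put $\rho_k=\rho(x_k)$, and let $\Gamma_k$ be the arc from $x_k$ to $x_{k+1}$. Its length is $\approx\rho_k\approx\rho_{k+1}$, and $\kappa\rho_k\le\delta$.

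Let $x_k(r,\varphi)$ denote the points of the graph at $x_k$. Let $w_k>0$ be its separation and put $m_k=w_k(1,0)$. Since $w_k\approx\rho_k$ at $r=\kappa\rho_k$, integrating \eqref{e:sub} gives
\begin{equation}\label{e:w}
|\nabla w_k|\lesssim\min\{(\rho_k/r)^{0.9},\ m_kr^{-1.1}\},\qquad m_k\lesssim\rho_k^{0.9}.
\end{equation}
By Lemma \ref{l:stair}(a) and uniqueness of lifts, $x_k(r,\varphi+2\pi)$ and $x_{k+1}(r,\varphi)$ lie on the same sheet, at distance $O(\rho_k)$. So the graphs fit together into an infinite-valued graph $u$ over $2\delta\le|\zeta|\le9$, with $u_p<u<u_q$. The numbers $m_k$ are comparable to the distances between its successive sheets over $\zeta=1$. Hence
\begin{equation}\label{e:sum}
a_k:=\rho_k+m_k\qquad\text{satisfies}\qquad\sum_ka_k\lesssim\delta .
\end{equation}

Orient $M$ so that these graphs have upward normal. The Weierstrass representation gives holomorphic functions $Z,Y,H$ and a meromorphic function $g$ on $M$ with
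\[
\zeta=Z+\overline Y,\qquad x_3=\re H,\qquad dH=2g\,dZ,\qquad dY=-g^2\,dZ .
\]
The length element is $|dZ|+|dY|$, so $Z$, $Y$ and $H$ are $1$-Lipschitz on $M$. We choose the additive constants so that they are $O(\delta)$ on $\Gamma$. On the graphs,
\[
g=\frac{2\,\partial_\zeta u}{1+\sqrt{1+|\nabla u|^2}},\qquad dZ=\frac{d\zeta+\bar g^2\,d\bar\zeta}{1-|g|^4}.
\]
Thus $g$ and the coefficients of $dZ$, $dY$ and $dH$ are smooth functions of $\nabla u$. Those of $dY$ vanish to second order at $\nabla u=0$, and $|dY|\le\eta^2|d\zeta|$.

It suffices to prove that
\begin{equation}\label{e:goal}
\Big|\int_\Gamma dY\Big|=\Big|\int_\Gamma g^2\,dZ\Big|\lesssim\delta^2\ell .
\end{equation}
Indeed, choosing the other side of $\Gamma$ reverses the orientation and replaces $dY$ by $d\overline Z$. So the same estimate bounds $\int_\Gamma dZ$, and hence $\zeta(q)=\int_\Gamma d\zeta$.

\subsubsection{The conjugate height}
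Let $Z_p,Y_p,H_p,g_p$ be the corresponding functions on $L_p$, regarded as functions of $\zeta$ and normalized to vanish at $0$. The map $Z_p$ is $C^1$-close to the identity. So $g_p=P(Z_p)$ and $H_p=2Q(Z_p)$, where $P=Q'$ is bounded and holomorphic on the disk of radius $10$, and $P(0)=Q(0)=0$. Put $G=H-2Q(Z)$. We claim that on the graphs and the helicoidal pieces, wherever $|\zeta|\le5$,
\begin{equation}\label{e:G}
|Z-Z_p|\lesssim\delta,\qquad|G|\lesssim\delta\ell .
\end{equation}

Points with $|\zeta|\lesssim\delta$ are at intrinsic distance $O(\delta)$ from $\Gamma$, so both quantities are $O(\delta)$ there. On $4\delta\le|\zeta|\le8$, interior estimates give
\begin{equation}\label{e:grad}
|\nabla(u-u_p)|\lesssim\delta/|\zeta| .
\end{equation}
Hence $|\nabla(Y-Y_p)|\lesssim(|\zeta|+\delta/|\zeta|)\,\delta/|\zeta|$. Radial integration gives $|Z-Z_p|=|Y-Y_p|\lesssim\delta$ on this region. It follows that $\re G=u-u_p+O(\delta)=O(\delta)$.

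For a large constant $C_0$, the differential of $\log Z$ with respect to $\log\zeta$ is within $1/2$ of the identity on the strip $C_0\delta\le|\zeta|\le7$ of the infinite-valued graph. So $\log Z$ is a conformal coordinate there, bi-Lipschitz to $\log\zeta$. The gradient estimate for the harmonic function $\re G$ gives
\[
|\zeta|\,|\nabla G|\lesssim\frac{\delta}{\min\{\log(|\zeta|/(C_0\delta)),\ \log(7/|\zeta|)\}} .
\]
Integrating radially from $|\zeta|=2C_0\delta$ proves \eqref{e:G}.

\subsubsection{The Gauss map on one turn}
On the graph at $x_k$, write $[F]=F(r,\varphi+2\pi)-F(r,\varphi)$ for the jump of a function $F$. Put
\[
b_k=|[Z](4,0)|,\qquad h_k=[H](4,0).
\]
We have $[Z]=-\overline{[Y]}$, and
\begin{equation}\label{e:jumpgrad}
|\nabla[H]|\lesssim|\nabla w_k|,\qquad|\nabla[Z]|\lesssim(|g|+|\nabla w_k|)\,|\nabla w_k| .
\end{equation}
Both jumps are $O(\rho_k)$ at $r=\kappa\rho_k$. Integrating \eqref{e:w} outward from there, or inward from $r=4$, gives for $r\le4$
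\begin{equation}\label{e:jump}
\begin{gathered}
|[Z]|+|[H]|\lesssim\rho_k^{0.9}r^{0.1},\qquad|[Z]|\lesssim b_k+m_kr^{-0.1},\\
[H](4,\varphi)=h_k+O(m_k).
\end{gathered}
\end{equation}

For $|z|\le3$ and $|\varphi|\le3\pi$, define the holomorphic functions
\[
P_{k,\varphi}(z)=\frac1{2\pi i}\int\frac{g\,dZ}{Z-z},\qquad P_k=P_{k,0},
\]
where the integral is over the arc $x_k(4,[\varphi-\pi,\varphi+\pi])$. They satisfy
\begin{equation}\label{e:P}
|P_k-P|\lesssim\delta,\qquad|P_{k,\varphi}-P_k|\lesssim m_k+b_k,\qquad|P_{k+1}-P_{k,2\pi}|\lesssim\rho_k .
\end{equation}
For the first bound, compare with Cauchy's formula on $L_p$, using \eqref{e:G} and \eqref{e:grad}. For the second, note that $\partial_\varphi P_{k,\varphi}$ is the jump of the integrand. For the third, apply Cauchy's theorem to the two arcs, whose endpoints are $O(\rho_k)$ apart.

We claim that at $x=x_k(r,\varphi)$, for $|\varphi|\le3\pi$,
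\begin{align}
|g-P_k(Z)|&\lesssim(\rho_k/r)^{0.9}&&\text{if }2\kappa\rho_k\le r\le2,\label{e:crude}\\
|g-P_k(Z)|&\lesssim a_k+b_k+|h_k|&&\text{if }1/2\le r\le2.\label{e:fine}
\end{align}
Put $z=Z(x)$ and consider the coordinate rectangle $[\kappa\rho_k,4]\times[\varphi-\pi,\varphi+\pi]$. Any point $y$ in it is joined to $x$, within the rectangle, by a path whose projection has length at most $3|\zeta(y)-\zeta(x)|$. Since $|dY|\le\eta^2|d\zeta|$, we get $|Z(y)-z|\ge\frac12|\zeta(y)-\zeta(x)|$. So $Z-z$ has only the simple zero $x$, and the residue theorem gives
\begin{equation}\label{e:res}
g(x)-P_{k,\varphi}(z)=\frac1{2\pi i}\int_{\mathcal C}\frac{g\,dZ}{Z-z},
\end{equation}
where $\mathcal C$ consists of the inner arc and the two radial sides. The radial sides have opposite orientations, and $|Z-z|\gtrsim r+t$ on them at radius $t$. By \eqref{e:w}, \eqref{e:jumpgrad} and \eqref{e:jump}, the right side of \eqref{e:res} is at most a constant times
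\[
\frac{\rho_k}r+\int_{\kappa\rho_k}^4\Big(\frac{|\nabla w_k|}{r+t}+\frac{|[Z]|}{(r+t)^2}\Big)\,dt\lesssim(\rho_k/r)^{0.9}.
\]
As $m_k+b_k\lesssim\rho_k^{0.9}$, this and \eqref{e:P} prove \eqref{e:crude}.

If $r\ge1/2$, subtract the constant $1/(Z(x_k)-z)$ from the kernel in \eqref{e:res}. Since $\int_{\mathcal C}g\,dZ=-\frac12[H](4,\varphi-\pi)$, the constant contributes $O(|h_k|+m_k)$. The remaining kernel is $O(t)$ at radius $t$, so it contributes at most a constant times
\[
\rho_k^2+\int_{\kappa\rho_k}^4\big(t\,|\nabla w_k|+|[Z]|\big)\,dt\lesssim a_k+b_k .
\]
This proves \eqref{e:fine}.

\subsubsection{The periods}
Since $P(0)=0$, \eqref{e:P} and \eqref{e:crude} give $|g|\lesssim\delta+r+(\rho_k/r)^{0.9}$ along $\varphi=0$. (For $r\le2\kappa\rho_k$ or $r\ge2$ this bound is trivial.) Insert it in \eqref{e:jumpgrad} and use both bounds in \eqref{e:w}:
\begin{equation}\label{e:b}
b_k\lesssim\rho_k+\int_{\kappa\rho_k}^4\big(\delta+r+(\rho_k/r)^{0.9}\big)|\nabla w_k|\,dr\lesssim a_k+\delta\rho_k^{0.9}.
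\end{equation}
In particular $\sum b_k^2\lesssim\delta^2$.

Let $y_k=H(x_k(4,0))-H_p(4)$. By \eqref{e:G}, $|y_k|\lesssim\delta\ell$. Comparing the graphs at $x_k$ and $x_{k+1}$ and using \eqref{e:jump}, we have
\[
h_k=y_{k+1}-y_k+O(\rho_k),\qquad|h_{k+1}-h_k|\lesssim a_k .
\]
Also $h_k\to0$ as $k\to\pm\infty$, so $|h_k|\lesssim\delta$ by \eqref{e:sum}. Summation by parts now gives
\begin{equation}\label{e:h}
\sum_k|h_k|^2\lesssim\sup_k|y_k|\sum_k|h_{k+1}-h_k|+\delta\sum_k\rho_k\lesssim\delta^2\ell .
\end{equation}

\subsubsection{Proof of \eqref{e:goal}}
Consider the forms
\[
\omega_k=(g-P_k(Z))^2\,dZ=-dY-P_k(Z)\,dH+P_k(Z)^2\,dZ,
\]
which are holomorphic where $|Z|<3$. On $\Gamma$ we have $P_k(Z)=O(\delta)$, so
\begin{equation}\label{e:reduce}
\int_\Gamma g^2\,dZ=\sum_k\int_{\Gamma_k}\omega_k+O(\delta^2).
\end{equation}

Let $\beta_k$ be a path of length $O(\rho_k)$ in the helicoidal piece from $x_k$ to $x_k(2\kappa\rho_k,0)$, followed by the radial path to $x_k(1,0)$. Let $\sigma_k$ be the arc $x_k(1,[0,2\pi])$, followed by a path of length $O(\rho_k)$ to $x_{k+1}(1,0)$. Then $\Gamma_k$ is homotopic to $\beta_k+\sigma_k-\beta_{k+1}$ in $\{|Z|<3\}$. By \eqref{e:crude}, $\int_{\beta_k}\omega_k=O(\rho_k)$, which tends to $0$ as $k\to\pm\infty$. Therefore
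\begin{equation}\label{e:tele}
\sum_k\int_{\Gamma_k}\omega_k=\sum_k\int_{\sigma_k}\omega_k-\sum_k\int_{\beta_{k+1}}(\omega_k-\omega_{k+1}).
\end{equation}
By \eqref{e:fine}, \eqref{e:sum}, \eqref{e:b} and \eqref{e:h}, the first sum on the right is $O(\delta^2\ell)$.

For the second, put $D_k=P_{k+1}-P_k$. By \eqref{e:P} and \eqref{e:b}, both $D_k$ and $D_k'$ are $O(a_k+\delta\rho_k^{0.9})$ on $|z|\le2$. Let $J_k$ be the primitive of $(g-P_{k+1}(Z))\,dZ$ along $\beta_{k+1}$ that vanishes at $x_{k+1}$. Then
\[
|J_k|\lesssim\min\{\rho_k^{0.9},\ \delta\ell\}.
\]
The first bound comes from \eqref{e:crude}. The second comes from \eqref{e:G} and \eqref{e:P}, because $dJ_k=\frac12dG+(P-P_{k+1})(Z)\,dZ$. Now
\[
\omega_k-\omega_{k+1}=2D_k(Z)\,dJ_k+D_k(Z)^2\,dZ .
\]
Integrating the first term by parts, we obtain
\[
\Big|\int_{\beta_{k+1}}(\omega_k-\omega_{k+1})\Big|\lesssim a_k\,\delta\ell+\delta\rho_k^{1.8}+(a_k+\delta\rho_k^{0.9})^2\lesssim a_k\,\delta\ell .
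\]
By \eqref{e:sum}, the second sum in \eqref{e:tele} is also $O(\delta^2\ell)$. With \eqref{e:reduce}, this proves \eqref{e:goal} and Lemma \ref{l:gap}. \qed

\subsection{Proof of Theorem \ref{t:main}}\label{s:main}

\subsubsection{Admissibility}
By (F1), near $0$ and after a rotation we can write $K=\{(\phi(t),t):t\in\mathcal E\}$, with $\mathcal E$ closed and $\phi$ of class $C^1$. By \eqref{e:lip}, $\phi'$ is Lipschitz on $\mathcal E$. Let $t<t'$ be points of $\mathcal E$ near $0$. Let $(t_j,t_j+\delta_j)$ be the components of $[t,t']\setminus\mathcal E$. Split $\int_t^{t'}(\phi'-\phi'(t))$ into the parts over $\mathcal E$ and over these intervals. Lemma \ref{l:gap} gives
\begin{align*}
|\phi(t')-\phi(t)&-\phi'(t)(t'-t)|\\
&\lesssim(t'-t)^2+\sum_j|\phi(t_j+\delta_j)-\phi(t_j)-\phi'(t_j)\delta_j|\\
&\lesssim(t'-t)^2+\sum_j\delta_j^2\,\ell(\delta_j)\lesssim(t'-t)^2\,\ell(t'-t),
\end{align*}
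since $t\,\ell(t)$ is increasing. So \eqref{e:adm} holds near each point of $K$. It is trivial for pairs of points in a compact set that are a definite distance apart. Hence every compact subset of $K$ is admissible.

\subsubsection{Closed curves}
Suppose that $K$ contains a simple closed curve $\mathcal S$. By (F1), $\mathcal S$ is a $C^1$ curve with unit tangent $\nu$, and the leaves $L_p$, $p\in\mathcal S$, fill a thin tube about it. Choose a smooth unit field $e$ on the tube that closely approximates $\nu$ on $\mathcal S$, and shrink the tube so that $e$ is transverse to the leaves. The points of $\Sigma_n$ in the tube at which $e$ is tangent can then accumulate only on $\mathcal S$.

By compactness of $\mathcal S$, Lemma \ref{l:stair} applies at each such point $x$, with the vector $e(x)$. By \eqref{e:rho}, $\rho(x)\to0$ uniformly, so $e$ is almost constant on the helicoidal pieces. Such pieces exist near every point of $\mathcal S$, and $\nn\cdot e$ changes sign on them. These points therefore form a nonempty union of smooth closed curves nearly parallel to $e$. Let $\mathcal S_n$ be one of the curves. It travels around the tube, so $\mathcal S_n\to\mathcal S$ as sets. It bounds a disk in $\Sigma_n$, which lies in the convex hull of $\mathcal S_n$.

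Let $p$ be a point of $\mathcal S$ farthest from the origin, so that $\nu(p)\perp p$. Take $x_n\in\mathcal S_n$ converging to $p$. Restrict the two graphs at $x_n$ from Lemma \ref{l:stair}(b) to a small fixed radius. They are transverse to $e$, so they miss $\mathcal S_n$, and they lie on opposite sides of it in $\Sigma_n$. Hence one of them lies in the disk. But each extends a definite distance from $x_n$ in a direction close to $p/|p|$, and so leaves the convex hull for large $n$. This is a contradiction.

This proves the first assertion of Theorem \ref{t:main}. The second follows from it and Theorem \ref{t:exist}; the empty set is realized by a constant sequence. \qed

\subsubsection{Proof of Corollary \ref{c:white}}
The unit tangent of a compact embedded $C^{1,1}$ arc satisfies \eqref{e:adm}, so (i) follows from Theorem \ref{t:exist}.

For (ii), redefine $\phi$ on each complementary interval of $\mathcal E$ as the cubic with the same values and derivatives at the ends, and extend it linearly past the extreme points. On an interval of length $\delta$, Lemma \ref{l:gap} and \eqref{e:lip} give $|\phi''|\lesssim\ell(\delta)$. The new function is $C^1$, and its derivative is unchanged, hence Lipschitz, on $\mathcal E$. Since $\ell$ decreases and $t\,\ell(t)$ increases, $\phi'$ has the stated modulus of continuity.

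The set in (iii) is admissible with $\nu=(0,0,1)$: two of its points at heights $t'<t$ are at distance $\approx t$, and their horizontal distance is at most $t^2\ell(t)$. So it is a blow-up set. Near the origin, an embedded $C^1$ curve containing it is the graph of a function $\phi$ with $\phi(0)=\phi'(0)=0$ and $|\phi(t)|=t^2\ell(t)$ for small $t=2^{-j}$. Thus $\sup_{[0,t]}|\phi'|\ge t\,\ell(t)$ for these $t$. \qed

\end{document}
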